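\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\title{Hurwitz Forms and the Moduli Space\\ of Stable Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
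\newcommand{\dv}{\mathrm{div}}
\newcommand{\git}{/\!\!/}

\begin{document}
\maketitle

\begin{abstract}
The Hurwitz form of a projective curve is the equation of its dual hypersurface. We embed a stable pointed curve by the third or any higher power of its log canonical bundle, and prove that its Hurwitz form and its marked points define a Kawamata log terminal Calabi--Yau pair on the dual projective space. It follows that $\Mb_{g,n}$ is the GIT quotient of the variety of tricanonical Hurwitz forms. Chow forms yield $\Mb_g$ only from the fifth power on. The exponent three is optimal, since bicanonical Hurwitz forms give Schubert's space of pseudostable curves. Finally, the canonical Hurwitz forms of all smooth curves of genus $g\geq 3$ are stable, including the hyperelliptic ones, and they lead to a projective compactification of the whole of $M_g$.
\end{abstract}

\section{Chow Forms, Hurwitz Forms and Moduli}

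Chow forms turn subvarieties of projective space into points of a representation. Moduli problems thereby become problems of geometric invariant theory (GIT). The best known instance is the construction of the moduli space $\Mb_g$ of stable curves by Mumford \cite{mumford} and, with Hilbert points, by Gieseker \cite{gieseker}. One embeds curves by a power $\omega^\nu$ of the canonical bundle, takes the closure of the set of their Chow forms, and passes to the quotient. Deligne and Mumford \cite{dm} had shown that $\nu=3$ suffices to embed every stable curve. However, the quotient equals $\Mb_g$ only for $\nu\geq5$. For $\nu=3$ and $\nu=4$ one gets the space $\Mb_g^{ps}$ of pseudostable curves, in which cusps replace elliptic tails \cite{schubert,hm}. For $\nu=2$ tacnodes appear, and the quotient is the log canonical model $\Mb_g(7/10)$ \cite{hh2}. For $\nu=1$ the Chow form does not even distinguish two hyperelliptic curves.

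The Chow form is the first of the coisotropic forms of a variety, which were introduced by Gel'fand, Kapranov and Zelevinsky \cite{gkz}. Kohn \cite{kohn} showed that their degrees are the polar degrees, and gave a direct way to recover the variety from any one of them. So each of these forms can serve as a coordinate for moduli, and one would like to know which moduli spaces they produce. A nonlinear irreducible curve has exactly one coisotropic form besides its Chow form. This is the \emph{Hurwitz form} \cite{sturmfels}, which defines the dual hypersurface.

This article determines the quotients of $\nu$-canonical Hurwitz forms for all $\nu\geq2$. The main result concerns singularities. Let $(C,p_1,\ldots,p_n)$ be a stable pointed curve over $\CC$, let $\nu\geq3$, and let $V$ be the space of sections of $\omega_C(\sum p_j)^\nu$. Write $\Delta_C$ for the Hurwitz form and $p_j^\vee$ for the hyperplane of sections vanishing at $p_j$. We prove that
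\[
\Bigl(\PP(V),\ \frac{2\nu-1}{4\nu+2}\,\dv(\Delta_C)+\frac{2\nu}{2\nu+1}\sum_{j=1}^n p_j^\vee\Bigr)
\]
is a Kawamata log terminal Calabi--Yau pair (Thm.~\ref{thm:klt}). This property implies GIT stability. We deduce that there are no further semistable points in the closure, and that the quotient is $\Mb_{g,n}$ (Thm.~\ref{thm:moduli}). For $\nu=2$ and $n=0$ the quotient is $\Mb_g^{ps}$ (Thm.~\ref{thm:bicanonical}). For $\nu=1$ the normalized quotient contains all of $M_g$, and its boundary points come from reduced curves whose singularities have $\delta$-invariant at most two (Thm.~\ref{thm:canonical}). In this last case we do not classify the boundary completely. For $g\geq4$, the two forms compare as follows.
\[
\begin{array}{r|c|c|c|c}
 & \nu=1 & \nu=2 & \nu=3,4 & \nu\geq5\\ \hline
\rule{0pt}{2.8ex}\text{Chow} & \text{loses hyperelliptic moduli} & \Mb_g(7/10) & \Mb_g^{ps} & \Mb_g\\
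\rule{0pt}{2.8ex}\text{Hurwitz} & \text{compactifies } M_g & \Mb_g^{ps} & \Mb_g & \Mb_g
\end{array}
\]

Earlier GIT constructions of $\Mb_{g,n}$ use Hilbert or Chow points of embeddings of higher degree \cite{bs,swinarski,lw}. Among them, Li and Wang \cite{lw} verify the stability of nodal curves directly. A reason to expect more stability from the Hurwitz form comes from Paul \cite{paul}, who expresses the K-energy as a difference of logarithmic norms of the Hurwitz form and the Chow form. The use of log canonical thresholds to prove stability is due to Hacking \cite{hacking} and Kim and Lee \cite{kl}. For $\nu\leq2$ we take reduced limits in the manner of Alexeev and Knutson \cite{ak}; quotients of spaces of such limits are constructed in \cite{hl}. Our treatment of $\nu=2$ adapts the potential stability argument of Gieseker and Mumford, which is developed in depth in \cite{bfmv}.

Section~\ref{sec:zeros} uses the zeros of a section as coordinates and estimates the Jacobian. From this we bound integrals of the Hurwitz form of a smooth curve in Section~\ref{sec:smooth}. These bounds are glued along the nodes of a stable curve in Section~\ref{sec:stable}. We construct $\Mb_{g,n}$ in Section~\ref{sec:moduli}, and treat $\nu\leq2$ in Section~\ref{sec:low}. First we extend the Hurwitz form to singular curves and recall the notions of stability that we need.

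\section{Preliminaries}

We work over $\CC$. A \emph{curve} is a reduced connected projective scheme of pure dimension one, and its genus is the arithmetic genus. A \emph{subcurve} is a non-empty union of components. We write $\PP(V)$ for the space of lines in a vector space $V$. The notation $a\lesssim b$ means that $a$ is at most a positive constant times $b$, and $a\approx b$ means $a\lesssim b\lesssim a$.

Let $C$ be a curve of genus $g$, and let $L$ be an ample line bundle of degree $d$ on it. Consider a vector space $V$ of dimension $N$ and a linear map $V\to H^0(C,L)$ whose image generates $L$. These data amount to a finite morphism $C\to\PP(V^*)$. A point $p\in C$ gives a hyperplane $p^\vee:=\{s\mid s(p)=0\}$ in $\PP(V)$.

The restriction of $V$ to each component of $C$ has dimension at least two. Hence the sections that vanish on no component form an open set $\PP(V)^\circ$ whose complement has codimension at least two. Their zero schemes $Z(s)$ form a finite flat cover of $\PP(V)^\circ$ of degree $d$, which is generically \'etale. The determinant of its trace form defines an effective divisor on $\PP(V)^\circ$.

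\begin{defn}
The \emph{Hurwitz form} $\Delta_C$ is the polynomial on $V$, unique up to a scalar, that defines the closure of this divisor in $\PP(V)$.
\end{defn}

On a base point free pencil, $\Delta_C$ cuts out the branch divisor; compare \cite{fp}. We collect some standard properties. As usual, $\delta_p$ denotes the colength of $\OO_{C,p}$ in its normalization.

\begin{prop}\label{prop:basic}
\hspace*{3mm}
\begin{enumerate}
\item If $Y_1,\ldots,Y_m$ are the components of the normalization of $C$, then
\begin{align}\label{eq:product}
\Delta_C(s)=\prod_{i=1}^m\Delta_{Y_i}(s|_{Y_i})\cdot\prod_{p\in\mathrm{Sing}(C)}s(p)^{2\delta_p}.
\end{align}
The degree of $\Delta_C$ is $D:=2d+2g-2$.
\item For a flat family of curves, finite over $\PP(V^*)\times S$ with $S$ regular and connected, the Hurwitz forms of the fibers define a morphism $S\to\PP(\Sym^DV^*)$.
\item Let $C$ be embedded in $\PP(V^*)$ and contain no line. Then the nonlinear irreducible factors of $\Delta_C$ define the duals of the components of $C$. In particular, $\Delta_C$ determines $C$. For a general point $s$ of such a dual, $Z(s)$ consists of smooth points of $C$, one of them double and the others simple.
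\end{enumerate}
\end{prop}

\begin{proof}
For the first part, restrict to a general line in $\PP(V)$. Over this line the cover is a finite morphism $f:C\to\PP^1$. The discriminant of $f_*\OO_C$ is that of its normalization times the square of the index, which gives \eqref{eq:product}. The degree follows from the Riemann--Hurwitz formula for the $Y_i$.

In a family, the trace form defines a divisor on an open subset of $\PP(V)\times S$, compatibly with base change. The complement of this subset has codimension at least two in each fiber. The closure of the divisor is Cartier and contains no fiber. Its restriction to a fiber agrees with the divisor of the Hurwitz form outside codimension two, and hence everywhere.

Finally, $Z(s)$ is non-reduced exactly if the hyperplane $s$ contains a singular point of $C$ or is tangent at a smooth point. So the third part follows from biduality in characteristic zero \cite[Ch.~1]{gkz}.
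\end{proof}

\subsection{Stability and Integrability}

Let $f_1,\ldots,f_m$ be non-zero forms on $V$, and let $c_1,\ldots,c_m$ be positive rational numbers. Put $B:=\sum c_j\,\dv(f_j)$. The pair $(\PP(V),B)$ is \emph{Kawamata log terminal} (klt) if all its log discrepancies are positive. Equivalently, $\prod|f_j|^{-2c_j}$ is locally integrable on $V\setminus\{0\}$ \cite[Sec.~3]{kollar}. The pair is \emph{Calabi--Yau} if $\sum c_j\deg f_j=N$.

Assume the latter condition. We regard $(f_1,\ldots,f_m)$ as a point in a product of projective spaces, polarized in the ratio $c_1:\ldots:c_m$. Given linear coordinates on $V$ and integer weights $\mathbf{w}=(w_1,\ldots,w_N)$, let $\mathbf{w}(f)$ be the least weight of a monomial of $f$. By the Hilbert--Mumford criterion \cite[Thm.~2.1]{mfk}, the point is semistable for $\SL(V)$ if and only if
\begin{align}\label{eq:hm}
\sum_j c_j\,\mathbf{w}(f_j)\leq w_1+\ldots+w_N
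\end{align}
for all coordinates and weights. It is stable if and only if the inequality is strict whenever the weights are not all equal.

\begin{lem}[{cf.~\cite{hacking,kl}}]\label{lem:kltStable}
If $(\PP(V),B)$ is a klt Calabi--Yau pair, then $(f_1,\ldots,f_m)$ is stable.
\end{lem}

\begin{proof}
Adding a constant to all weights changes both sides of \eqref{eq:hm} by the same amount. So we may assume $w_1=0$ and $w_i\geq0$, with some $w_i>0$. Then $\mathbf{w}$ is a monomial valuation on the chart $x_1=1$. Its log discrepancy is $\sum w_i-\sum c_j\mathbf{w}(f_j)$, and this is positive.
\end{proof}

The following constants will be used throughout. For an integer $\nu\geq2$, put
\[
\beta:=\frac1{2\nu+1},\qquad c:=\frac12-\beta=\frac{2\nu-1}{4\nu+2}.
\]
If $(C,p_1,\ldots,p_n)$ is a stable pointed curve and $V=H^0(C,\omega_C(\sum p_j)^\nu)$, then $d=\nu(2g-2+n)$ and $N=d+1-g$. From $2\nu\beta=1-\beta$ we get
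\begin{align}\label{eq:cy}
cD+(1-\beta)n=N.
\end{align}

\section{Zeros as Coordinates}
\label{sec:zeros}

Where the Hurwitz form is small, some zeros of the section are close to each other, and they move quickly when the section varies. On the other hand, the zeros stay in a set of finite volume. In this section we make both statements quantitative.

Let $Y$ be a smooth curve, $L$ an ample and globally generated line bundle of degree $d$, and $V=H^0(Y,L)$. Let $P\subseteq Y$ be a finite set, possibly empty. Fix $s_0\in V\setminus\{0\}$ with zero divisor $Z_0$. Choose disjoint closed coordinate discs around the points of $Z_0\cup P$ and trivialize $L$ over them. We place the discs in $\CC$ such that their union $\Omega$ has diameter at most one. For $s$ in a small neighborhood $\UU$ of $s_0$, all zeros $z_1,\ldots,z_d$ of $s$ lie in the interior of $\Omega$, and
\[
s(z)=u_s(z)\prod_{i=1}^d(z-z_i)\quad\text{on }\Omega.
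\]
Here $u_s$ is holomorphic without zeros, and it tends uniformly to $u_{s_0}$ for $s\to s_0$. The algebra of $Z(s)$ is $\CC[z]/(\prod(z-z_i))$. Therefore
\begin{align}\label{eq:vandermonde}
|\Delta_Y(s)|\approx\prod_{i<j}|z_i-z_j|^2\quad\text{on }\UU.
\end{align}

Let $U\subseteq H^0(Y,L(-P))\subseteq V$ be a subspace with basis $\sigma_1,\ldots,\sigma_e$. Put $\pi(z):=\prod_{p\in P}(z-p)$. For $\sigma\in U$, the holomorphic function $\tilde\sigma:=\sigma/\pi$ represents $\sigma$ as a section of $L(-P)$. If $s\in\UU$ has simple zeros, we define $M(s)$ as the largest absolute value of an $e\times e$-minor of the $d\times e$-matrix
\[
\left(\frac{\tilde\sigma_j(z_i)}{s'(z_i)}\right)_{i,j}.
\]
All integrals below use Lebesgue measure and omit the zero set of the Hurwitz form.

\begin{lem}\label{lem:volume}
Let $A\subseteq V$ be a translate of $U$. Its elements have a common value $t_p$ at each $p\in P$. If these values are non-zero, then
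\[
\int_{A\cap\UU}M^2\lesssim\Bigl(1+\sum_{p\in P}\bigl|\log|t_p|\bigr|\Bigr)^e,
\]
with a constant that does not depend on $A$.
\end{lem}

\begin{proof}
Let $\tilde A$ be the set of tuples $(s,z_1,\ldots,z_e)$ such that $s\in A\cap\UU$ has simple zeros, the $z_i$ are among them, and $\det(\sigma_j(z_i))\neq0$. The projection $\tilde A\to A$ is a local isomorphism. The projection $\tilde A\to\Omega^e$ is injective, since the difference of two sections over the same point lies in $U$ and vanishes at $z_1,\ldots,z_e$.

The derivative of $z_i$ in the direction $\sigma\in U$ is $-\sigma(z_i)/s'(z_i)$. Hence the form $\bigwedge_i dz_i/\pi(z_i)$ equals $\pm\det(\tilde\sigma_j(z_i)/s'(z_i))$ times the volume form of $A$. Every non-zero minor arises from a point of $\tilde A$. So the integral in question is at most the integral of $\prod_i|\pi(z_i)|^{-2}$ over the image of $\tilde A$ in $\Omega^e$. As $\Omega$ has diameter at most one, every zero $z_i$ of $s$ satisfies $|t_p|=|s(p)|\lesssim|p-z_i|$. The integral of $|\pi|^{-2}$ over the part of $\Omega$ given by these inequalities is $\lesssim1+\sum_p|\log|t_p||$.
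\end{proof}

For a divisor $0\leq Z\leq Z_0$, consider the codimension in $U$ of the space of all $\sigma$ such that $\tilde\sigma$ vanishes on $Z$. Let $r(m)$ be the minimum of this number over all such $Z$ of degree $m$.

\begin{lem}\label{lem:jacobian}
Assume $r(d)=e$. After shrinking $\UU$, the following holds for all $s\in\UU$ with simple zeros.
\begin{enumerate}
\item Let $1\leq b\leq d$ and $r(d-b)=d-b$. Then, for each $S\subseteq\{1,\ldots,d\}$ of size $b$,
\begin{align}\label{eq:subset}
M(s)\gtrsim|\Delta_Y(s)|^{-1/2}\prod_{i<j\text{ in }S}|z_i-z_j|.
\end{align}
In particular, $M\gtrsim|\Delta_Y|^{-\alpha}$ for $\alpha=\frac12-\frac{b(b-1)}{2d(d-1)}$, provided $d\geq2$.
\item If $d$ is even and $r(m)\geq m/2$ for all $m$, then $M\gtrsim|\Delta_Y|^{-1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
We order the zeros following Leja \cite{leja}. Put $q_j(z):=\prod_{h\leq j}(z-z_h)$, and choose $z_{j+1}$ among the remaining zeros such that $\rho_{j+1}:=|q_j(z_{j+1})|$ is maximal. Then $|q_j(z_i)|\leq\rho_{j+1}$ for all $i$. Moreover,
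\[
1=\rho_1\geq\rho_2\geq\ldots\geq\rho_d\quad\text{and}\quad\rho_1\cdots\rho_d\approx|\Delta_Y(s)|^{1/2}.
\]
If one of the estimates failed in every neighborhood of $s_0$, the quotient of its two sides would tend to zero along a sequence $s\to s_0$. After passing to a subsequence, each $z_i$ converges. So it suffices to prove the estimates for the tail of such a sequence. The limits $z_i^0$ enumerate $Z_0$.

For $1\leq m\leq d$, let $\ell_m\in U^*$ send $\sigma$ to the divided difference of $\tilde\sigma/u_s$ at the last $m$ zeros:
\begin{align}\label{eq:divided}
\ell_m(\sigma):=\sum_{x\in\Omega}\mathrm{Res}_x\,\frac{\tilde\sigma(z)\,dz}{u_s(z)\prod_{h>d-m}(z-z_h)}
=\sum_{i=1}^dq_{d-m}(z_i)\,\frac{\tilde\sigma(z_i)}{s'(z_i)}.
\end{align}
The sum of residues is a contour integral over $\partial\Omega$, so $\ell_m$ tends to the analogous functional $\ell_m^0$ for the points $z_i^0$. By Newton's interpolation formula, $\ell_1^0,\ldots,\ell_m^0$ vanish on $\sigma$ if and only if $\tilde\sigma$ vanishes on the divisor $\sum_{h>d-m}z_h^0$. Hence these functionals span a space of dimension at least $r(m)$.

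Let $m_1<\ldots<m_e$ be the indices at which this dimension grows. Then the $\ell^0_{m_j}$ form a basis of $U^*$, so $\det(\ell_{m_j}(\sigma_h))$ stays away from zero. The Cauchy--Binet formula, applied to the last expression in \eqref{eq:divided}, yields
\begin{align}\label{eq:binet}
1\lesssim M(s)\prod_{j=1}^e\rho_{d+1-m_j}.
\end{align}

In the first case, $m_j=j$ for $j\leq d-b$. Thus the product in \eqref{eq:binet} is at most $\rho_{b+1}\cdots\rho_d$, and $M(s)\gtrsim|\Delta_Y(s)|^{-1/2}\rho_1\cdots\rho_b$. The Vandermonde determinant of the zeros indexed by $S$ equals $\det(q_j(z_i))_{i\in S,\,0\leq j<b}$. Its absolute value is at most $b!\,\rho_1\cdots\rho_b$, which proves \eqref{eq:subset}. Each pair $i<j$ lies in the fraction $b(b-1)/(d(d-1))$ of all subsets $S$. So the geometric mean of the inequalities \eqref{eq:subset} gives the exponent $\alpha$.

In the second case, $m_j\leq2j-1$ for $j\leq d/2$. The product in \eqref{eq:binet} is then at most $\rho_2\rho_4\cdots\rho_d\leq(\rho_1\cdots\rho_d)^{1/2}$.
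\end{proof}

\section{Smooth Curves}
\label{sec:smooth}

We now specialize to $L=\omega_Y(P)^\nu$ with $\nu\geq2$. Let $Y$ have genus $g$, put $k:=|P|$, and assume that $w:=2g-2+k$ is positive. Then $d=\nu w$. For an effective divisor $Z$ of degree $d-w-1$, the bundle $L(-P-Z)$ has degree $2g-1$. So $Z$ imposes independent conditions on $H^0(L(-P))$, and we can use Lemma~\ref{lem:jacobian} with $b=w+1$. The resulting exponent satisfies $\alpha\geq c$ if and only if $(w+1)(2\nu+1)\leq2\nu(\nu w-1)$, that is,
\begin{align}\label{eq:range}
w\,(2\nu^2-2\nu-1)\geq4\nu+1.
\end{align}
This holds for $\nu\geq4$, for $\nu=3$ and $w\geq2$, and for $\nu=2$ and $w\geq3$. The case without marked points follows at once.

\begin{thm}\label{thm:smooth}
Let $Y$ be a smooth curve of genus $g$ and $V=H^0(Y,\omega_Y^\nu)$.
\begin{enumerate}
\item If $\nu\geq3$ and $g\geq2$, or if $\nu=2$ and $g\geq3$, then $(\PP(V),c\,\dv(\Delta_Y))$ is klt.
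\item If $\nu=1$ and $g\geq3$, then $(\PP(V),\frac14\dv(\Delta_Y))$ is klt.
\end{enumerate}
In all these cases, $\Delta_Y$ is stable.
\end{thm}

\begin{proof}
Fix $s_0\neq0$. Take $P=\emptyset$ and let $U$ be a complement of $s_0$ in $V$, so that $s_0+U$ is an affine chart of $\PP(V)$. Only the multiples of $s_0$ vanish on $Z_0$, so $r(d)=e$. A subdivisor of $Z_0$ imposes as many conditions on $U$ as on $V$.

In the first case, \eqref{eq:range} holds, and Lemma~\ref{lem:jacobian} gives $|\Delta_Y|^{-c}\lesssim M$ near $s_0$. In the second case, a subdivisor $Z\leq Z_0$ of degree $m$ is special. It imposes $m+1-h^0(\OO_Y(Z))$ conditions, and this is at least $m/2$ by Clifford's theorem. Hence $|\Delta_Y|^{-1/4}\lesssim M$. In both cases, $M^2$ is integrable near $s_0$ by Lemma~\ref{lem:volume}.

Stability follows from Lemma~\ref{lem:kltStable}, because $N/D=c$ for $\nu\geq2$, and $N/D=g/(6g-6)\leq1/4$ for $\nu=1$.
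\end{proof}

For the components of a stable curve, we need a version in which the values at the special points are prescribed. Assume $k\geq1$, fix a norm on $V=H^0(Y,L)$, and identify the fibers of $L$ over $P$ with $\CC$. The evaluation map $V\to\CC^k$ is surjective. Its fiber $A_t$ over $t$ is a translate of $U:=H^0(L(-P))$, which has dimension $e=N-k$.

\begin{prop}\label{prop:fiber}
Let $\nu\geq3$. For all $R>0$ and $t\in(\CC\setminus\{0\})^k$, we have
\[
\int_{\{s\in A_t\,\mid\,R/2\leq\|s\|\leq R\}}|\Delta_Y|^{-2c}\ \lesssim\ \prod_{p\in P}(R\,|t_p|)^{-\beta},
\]
with a constant that does not depend on $R$ and $t$.
\end{prop}

\begin{proof}
By \eqref{eq:cy} we have $2e-2cD=-2\beta k$. So both sides are homogeneous of the same degree in $(R,t)$, and we may assume $R=1$. Then only bounded $t$ matter. By compactness, it is enough to bound the integral over $A_t\cap\UU$, where $\UU$ is a small neighborhood of a fixed $s_0\neq0$. Since $H^0(\OO_Y(-P))=0$, we have $r(d)=e$.

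If \eqref{eq:range} holds, then $|\Delta_Y|^{-c}\lesssim M$. Lemma~\ref{lem:volume} gives a logarithmic bound, which is better than claimed. It remains to treat $\nu=3$ and $w=1$. Here
\[
d=3,\qquad\beta=\tfrac17,\qquad c=\tfrac5{14},\qquad(g,k)=(1,1)\text{ or }(0,3).
\]
Let $\varepsilon$ be the diameter of $\{z_1,z_2,z_3\}$. From \eqref{eq:subset} with $b=2$ and from $|\Delta_Y|\lesssim\varepsilon^6$, we get
\begin{align}\label{eq:cubic}
|\Delta_Y|^{-c}\lesssim M\,|\Delta_Y|^{1/7}\varepsilon^{-1}\lesssim M\,\varepsilon^{-1/7}.
\end{align}
This settles the claim unless $Z_0=3q$ for a point $q$. We distinguish four cases.

\emph{Genus one, $P=\{p\}$ and $q\neq p$.} The bundle $L(-p-2q)=\OO_Y(q-p)$ has no sections, so $r(2)=2$. Lemma~\ref{lem:jacobian} with $b=1$ gives $|\Delta_Y|^{-1/2}\lesssim M$, and we conclude as before.

\emph{Genus one and $P=\{q\}$.} Use a flat coordinate centered at $q$. Abel's theorem gives $z_1+z_2+z_3=0$. Hence $|z_i|\leq\varepsilon$ and $|t_q|\lesssim\varepsilon^3$. By \eqref{eq:cubic} we have $|\Delta_Y|^{-2c}\lesssim M^2|t_q|^{-2/21}$. Since $2/21<\beta$, Lemma~\ref{lem:volume} proves the claim.

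\emph{Genus zero and $q\notin P$.} Now $U$ is spanned by the binary cubic $\sigma$ that vanishes on $P$, and the $A_t$ are parallel lines with a coordinate $a$. As $\sigma(q)\neq0$, the discriminant of $s_0+a\sigma$ has a zero of order two at $a=0$. By the Weierstrass preparation theorem, $|\Delta_Y|\approx|a-a_1||a-a_2|$ on $A_t\cap\UU$, for some $a_1,a_2$ depending on $t$. Since $4c<2$, the Cauchy--Schwarz inequality bounds the integral independently of $t$.

\emph{Genus zero and $q\in P$.} Choose a coordinate with $P=\{0,1,\infty\}$ and $q=0$. The sections in $A_t\cap\UU$ are
\[
s=t_\infty\bigl(z^3+(\kappa-a)z^2+az+\tau\bigr).
\]
Here $|t_\infty|\approx1$, the numbers $\kappa$ and $\tau=t_0/t_\infty$ are small and constant on $A_t$, and $a$ is a small coordinate on $A_t$. For $\kappa=\tau=0$ the discriminant of the monic cubic is $a^4-4a^3$. So $|\Delta_Y|\approx\prod_{j=1}^3|a-a_j|$, with three small roots $a_j$.

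Give $\kappa,a,\tau$ the weights $1,2,3$. The terms of lowest weight in the discriminant are
\[
F=-4a^3+\kappa^2a^2+18\kappa\tau a-4\kappa^3\tau-27\tau^2.
\]
As a polynomial in $a$, this has a triple root only for $\kappa=\tau=0$. This is clear if $\kappa=0$. For $\kappa=1$, the coefficients of $a^2$ and $a$ force the root to be $1/12$ and $\tau=-1/216$. But then the constant term is $31/1728$ instead of $4/1728$.

Put $\rho:=|\kappa|+|\tau|^{1/3}$. The point $(\kappa/\rho,\tau/\rho^3)$ lies in a compact set that avoids the origin. As $\rho\to0$, the numbers $a_j/\rho^2$ approach the roots of $F$ at this point, uniformly. So after shrinking $\UU$, the diameter $\eta$ of $\{a_1,a_2,a_3\}$ satisfies $\eta\gtrsim\rho^2\geq|\tau|^{2/3}$. Finally,
\[
\int_\CC\prod_{j=1}^3|a-a_j|^{-5/7}\lesssim\eta^{2-15/7}\lesssim|t_0|^{-2/21}.
\]
By scaling, it suffices to check the first inequality for $\eta=1$. Then the integral converges uniformly at infinity because $15/7>2$. At every point, one of the three distances is at least $1/2$, and the other two factors are handled by Cauchy--Schwarz as above.
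\end{proof}

\section{Stable Curves}
\label{sec:stable}

We are ready to prove the main result.

\begin{thm}\label{thm:klt}
Let $(C,p_1,\ldots,p_n)$ be a stable pointed curve, let $\nu\geq3$, and put $V=H^0(C,\omega_C(\sum p_j)^\nu)$. Then $\PP(V)$, together with the divisor
\[
B_C:=c\,\dv(\Delta_C)+(1-\beta)\sum_{j=1}^np_j^\vee,
\]
is a klt Calabi--Yau pair.
\end{thm}

\begin{proof}
The Calabi--Yau condition is \eqref{eq:cy}. If $C$ is smooth and $n=0$, Theorem~\ref{thm:smooth} applies. Otherwise, each component $Y_i$ of the normalization carries a non-empty set $P_i$ of points over the nodes and the marked points. The line bundle $\omega_C(\sum p_j)^\nu$ pulls back to $\omega_{Y_i}(P_i)^\nu$. Trivialize it at the nodes and the marked points. A section $s\in V$ is then given by arbitrary values $t_p$ at these points, together with sections $s_i$ on the $Y_i$ that take these values. Nodes have $\delta_p=1$, so by \eqref{eq:product} we have to integrate
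\[
\prod_i|\Delta_{Y_i}(s_i)|^{-2c}\prod_{p\text{ node}}|t_p|^{-4c}\prod_{p\text{ marked}}|t_p|^{-2(1-\beta)}.
\]
By homogeneity, it is enough to do so over the set $1/2<\max_i\|s_i\|\leq1$. Up to measure zero, this set is the union of the regions
\[
R_i/2<\|s_i\|\leq R_i\quad\text{for all }i,
\]
where $R_i=2^{-m_i}$ for non-negative integers $m_i$ with $\min_im_i=0$.

In such a region, we first integrate over the $s_i$ with the values $t_p$ fixed. By Proposition~\ref{prop:fiber}, each point of $P_i$ contributes a factor $(R_i|t_p|)^{-\beta}$. The remaining integral is a product of integrals in one variable. A marked point on $Y_i$ gives
\[
R_i^{-\beta}\int_{|t|\lesssim R_i}|t|^{-\beta-2(1-\beta)}\approx1.
\]
Consider a node with branches on $Y_i$ and $Y_j$, where $i=j$ is allowed. Since $2-2\beta-4c=2\beta$, it gives
\[
(R_iR_j)^{-\beta}\int_{|t|\lesssim\min(R_i,R_j)}|t|^{-2\beta-4c}\approx\frac{\min(R_i,R_j)^{2\beta}}{(R_iR_j)^\beta}=2^{-\beta|m_i-m_j|}.
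\]
As $C$ is connected and some $m_i$ vanishes, the sum of $|m_i-m_j|$ over all nodes is at least $\max_im_i$. Hence the integral over the region is $\lesssim2^{-\beta\max_im_i}$, with a constant that is independent of the region. The number of regions with a given value of $\max_im_i$ grows polynomially. So the sum over all regions converges.
\end{proof}

\begin{ex}
Let $g=n=1$ and $\nu=3$. A smooth curve is then a plane cubic with a marked flex $p$. Its dual is a sextic with nine cusps, and $p^\vee$ is the tangent line at one of them. Their coefficients in $B_C$ are $5/14$ and $6/7$. At that cusp, the valuation with weights $(2,3)$ has log discrepancy $5-6\cdot\frac5{14}-3\cdot\frac67=\frac27$. In contrast, the Hurwitz form of a cuspidal cubic is a cubic times the cube of a linear form. This line gets the coefficient $15/14>1$, which violates \eqref{eq:hm}. \hfill$\diamondsuit$
\end{ex}

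\section{The Deligne--Mumford Space Revisited}
\label{sec:moduli}

Fix $g,n$ with $2g-2+n>0$, an integer $\nu\geq3$, and a vector space $V$ of dimension $N=\nu(2g-2+n)+1-g$. We use the following facts from \cite{dm,knudsen,acg}. The stack $\overline{\mathcal M}_{g,n}$ of stable pointed curves is a smooth, irreducible and proper Deligne--Mumford stack, in which the smooth curves are dense. The bundle $\omega_C(\sum p_j)^\nu$ is very ample. The stable pointed curves embedded in $\PP(V^*)$ by its complete linear system form a smooth locally closed subscheme $\FF$ of the Hilbert scheme of pointed curves, and $\overline{\mathcal M}_{g,n}=[\FF/\PGL(V)]$.

By Proposition~\ref{prop:basic}, we have an equivariant morphism
\begin{align*}
\Phi:\FF&\longrightarrow\PP(\Sym^DV^*)\times\PP(V^*)^n,\\
(C,p_1,\ldots,p_n)&\longmapsto(\Delta_C,p_1,\ldots,p_n).
\end{align*}

\begin{defn}
The \emph{variety of $\nu$-canonical Hurwitz forms} $\HH_{g,n}^\nu$ is the Zariski closure of the image of the smooth curves under $\Phi$. It is polarized by $\OO(2\nu-1,4\nu,\ldots,4\nu)$. For $n=0$ and $g\geq3$, we define $\HH_g^1$ and $\HH_g^2$ in the same way, with $N=g$ and $N=3g-3$.
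\end{defn}

\begin{thm}\label{thm:moduli}
Let $\nu\geq3$ and $\HH=\HH_{g,n}^\nu$. Every semistable point of $\HH$ is stable, and $\Phi$ is an isomorphism from $\FF$ onto the semistable locus $\HH^{ss}$. Consequently,
\[
[\HH^{ss}/\PGL(V)]\cong\overline{\mathcal M}_{g,n}\quad\text{and}\quad\HH\git\SL(V)\cong\Mb_{g,n}.
\]
\end{thm}

\begin{proof}
The ratio $c:(1-\beta)$ equals $(2\nu-1):4\nu$. So Theorem~\ref{thm:klt} and Lemma~\ref{lem:kltStable} show that $\Phi(\FF)$ consists of stable points. We will prove that $\Phi:\FF\to\HH^{ss}$ is proper, injective and unramified. Then it is a closed immersion with dense image in a reduced scheme, and hence an isomorphism.

Let $K=\CC((x))$, and let $f\in\FF(K)$ be such that $\Phi(f)$ has a semistable limit. The moduli stack is proper. So after a finite extension of $K$ we can write $f=\gamma f'$, where $\gamma\in\SL(V)(K)$ and $f'$ has a limit in $\FF$. The limits of $\Phi(f)$ and $\Phi(f')$ have the same image in the GIT quotient. The second one is stable, so they lie in the same orbit. The action on the stable locus is proper \cite[Cor.~2.5]{mfk}. Thus $\gamma$ has a limit in $\SL(V)$, and $f$ has a limit in $\FF$. This shows properness.

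The curves in $\FF$ contain no lines, so $\Phi$ is injective by Proposition~\ref{prop:basic}.

Finally, consider a tangent vector in the kernel of $d\Phi$. It leaves the marked points unchanged. Near a general point of a component of $C$, it deforms a local parametrization $y(z)\in V^*$ to $y(z)+\epsilon v(z)$, where $\epsilon^2=0$. Let $s$ be a general hyperplane tangent at $y(0)$. Its zero scheme has a double point at $z=0$ and is reduced elsewhere. Hence the discriminant of the deformed zero scheme is a unit times $\epsilon\langle s,v(0)\rangle$. The deformed Hurwitz form is a multiple of $\Delta_C$, so it still vanishes at $s$. Therefore $\langle s,v(0)\rangle=0$ for all such $s$. This means that the normal vector field of the deformation vanishes on a dense subset of $C$. Since $C$ is reduced, it vanishes identically.
\end{proof}

Only the properness of the moduli stack entered this argument, so it also proves that $\Mb_{g,n}$ is projective. Moreover, Deligne--Mumford stability can now be read off from the singularities of a divisor in projective space.

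\begin{cor}
Let $\nu\geq3$ and $(\Delta,p_1,\ldots,p_n)\in\HH^\nu_{g,n}$. Put $B=c\,\dv(\Delta)+(1-\beta)\sum p_j^\vee$. Then $(\PP(V),B)$ is log canonical if and only if it is klt, if and only if the point comes from a $\nu$-canonically embedded stable pointed curve.
\end{cor}

\begin{proof}
Log canonical means that all log discrepancies are non-negative. This implies semistability by the proof of Lemma~\ref{lem:kltStable}. Now apply Theorems~\ref{thm:moduli} and~\ref{thm:klt}.
\end{proof}

\section{Canonical and Bicanonical Curves}
\label{sec:low}

From now on let $n=0$ and $g\geq3$. We put $\theta:=D/N$. Thus $\theta=6-6/g$ for $\nu=1$, and $\theta=10/3$ for $\nu=2$. Using the weights $0$ and $1$ in \eqref{eq:hm}, we get the following test.

\begin{lem}\label{lem:test}
If a semistable form of degree $D$ on $V$ has a factor of degree $m$ that is a polynomial in $h$ linear forms, then $m\leq\theta h$. \qed
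\end{lem}

We first describe the points of $\HH_g^\nu$ geometrically. Each of them is the limit of the Hurwitz form of a smooth $\nu$-canonically embedded curve over $K=\CC((x))$. Let $\mathcal C$ be the normalization of the closure of this curve in projective space over $\CC[[x]]$. We adjoin a root of $x$ whose order is divisible by all multiplicities in the special fiber, and normalize again. Then the special fiber $C$ is reduced; compare \cite{ak}. It is a connected curve of genus $g$ with a finite morphism to $\PP(V^*)$. We call it the \emph{reduced limit}. By Proposition~\ref{prop:basic}, the given point of $\HH_g^\nu$ is $\Delta_C$. If it is semistable, then \eqref{eq:product} and Lemma~\ref{lem:test} show
\begin{align}\label{eq:delta}
2\delta_p\leq\theta\quad\text{for all }p\in C.
\end{align}

\begin{thm}\label{thm:canonical}
The canonical Hurwitz form defines an injective morphism $M_g\to\HH_g^1\git\SL(V)$. It identifies $M_g$ with a dense open subset of the normalization of this projective variety. Every semistable point of $\HH_g^1$ is the Hurwitz form of a finite morphism from a reduced curve of genus $g$ whose singular points satisfy $\delta_p\leq2$.
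\end{thm}

\begin{proof}
By Theorem~\ref{thm:smooth}, the forms of all smooth curves are stable. So the morphism exists, and two curves have the same image only if their forms lie in one orbit. As in Andreotti's proof of the Torelli theorem \cite{andreotti}, this orbit determines the curve. Indeed, for a non-hyperelliptic curve the zero set of the form is the dual of the canonical model. For a hyperelliptic curve, it is the union of the dual of a rational normal curve and the hyperplanes given by the $2g+2$ branch points on it. Hence the morphism is injective and birational. Since $M_g$ is normal, the second assertion follows from Zariski's main theorem. The last one is \eqref{eq:delta}.
\end{proof}

By contrast, canonical Hilbert points can be semistable for non-reduced curves, and for curves with singularities whose $\delta$-invariant grows with $g$ \cite{afs}.

A curve is \emph{pseudostable} if its singularities are nodes and ordinary cusps, its dualizing sheaf is ample, and it has no \emph{elliptic tail}, i.e., no connected subcurve of genus one that meets the rest in a single point. For $g\geq3$, these curves form a smooth, irreducible and proper Deligne--Mumford stack with coarse space $\Mb_g^{ps}$ \cite{schubert,hh1,bfmv}. On each connected subcurve $Y$, of genus $g_Y$, the degree of $\omega^2$ is at least $2g_Y+1$. So $\omega^2$ is very ample by \cite[Thm.~1.1]{cfhr}. As in Section~\ref{sec:moduli}, we get a smooth scheme $\FF^{ps}$ of bicanonically embedded pseudostable curves and a morphism $\Phi:\FF^{ps}\to\HH_g^2$.

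\begin{prop}\label{prop:potential}
Let $\nu=2$, and let $C$ be a reduced limit such that $\Delta_C$ is semistable. Then $C$ is pseudostable, and $C\to\PP(V^*)$ is its bicanonical embedding.
\end{prop}

\begin{proof}
By \eqref{eq:delta}, every singular point has $\delta_p=1$, so it is a node or an ordinary cusp. Let $L$ be the pullback of $\OO(1)$ to $\mathcal C$. For a subcurve $Y\subseteq C$, let $d_Y$ and $w_Y$ be the degrees of $L$ and $\omega_C$ on $Y$. Let $k_Y$ be the number of nodes joining $Y$ to the rest, so that $w_Y=k_Y-2\chi(\OO_Y)$. Finally, let $h_Y$ be the dimension of the image of $V$ in $H^0(Y,L)$. The factors in \eqref{eq:product} that belong to components of $Y$ or to points of $Y$ depend only on $s|_Y$. Lemma~\ref{lem:test} gives
\begin{align}\label{eq:subcurve}
2d_Y+w_Y+k_Y\leq\tfrac{10}3\,h_Y.
\end{align}

We claim that $H^1(C,L)=0$. Otherwise there is a non-zero map $L|_C\to\omega_C$. Let $Y$ be a connected component of its support, of genus $g_Y$. The map vanishes at the nodes joining $Y$ to the rest, so it induces an injection $L|_Y\to\omega_Y$. Hence $2\leq h_Y\leq g_Y$. Comparing degrees shows $Y\neq C$, so $k_Y\geq1$. For a general $s\in V$, the sequence
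\[
0\longrightarrow\OO_Y\stackrel{s}{\longrightarrow}L|_Y\longrightarrow L|_{Z(s)\cap Y}\longrightarrow0
\]
gives $h^0(Y,L)\leq d_Y+1$. In case of equality, $H^1(\OO_Y)\to H^1(L|_Y)$ is an isomorphism. By duality, every section of $\omega_Y$ then vanishes on $Z(s)\cap Y$. These sets sweep out a dense subset of $Y$, which contradicts $g_Y>0$. So $h_Y\leq d_Y$. Now the left side of \eqref{eq:subcurve} equals $2d_Y+2g_Y-2+2k_Y\geq4h_Y$, a contradiction.

It follows that $H^1(Y,L)=0$ for every subcurve, and so $h_Y\leq d_Y+(k_Y-w_Y)/2$. With this, \eqref{eq:subcurve} becomes
\begin{align}\label{eq:balanced}
2w_Y-d_Y\leq k_Y/2.
\end{align}
For $Y=C$, inequality \eqref{eq:subcurve} says $h_C\geq N$. Thus $V\to H^0(C,L)$ is an isomorphism.

The line bundle $\omega_{\mathcal C/\CC[[x]]}^2\otimes L^{-1}$ is trivial on the generic fiber. A generator of its module of sections does not vanish identically on $C$. Let $Y$ be the union of the components on which it is not identically zero. The generator vanishes at the $k_Y$ joining nodes, so $2w_Y-d_Y\geq k_Y$. By \eqref{eq:balanced} we get $k_Y=0$, that is, $Y=C$. The bundle has total degree zero, so the generator has no zeros on $C$. Hence $L|_C\cong\omega_C^2$, and $\omega_C$ is ample.

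It remains to exclude an elliptic tail $E$, attached at a point $p$. It would be irreducible, with $L|_E\cong\OO_E(2p)$. Let $s_E\in V$ be the section with divisor $2p$ on $E$, extended by zero. Choose coordinates on $V$ such that $s_E$ is the first basis vector. By \eqref{eq:product}, the first coordinate occurs only in the factor $\Delta_E(s|_E)$ of $\Delta_C$. This factor is a quartic that vanishes at $s_E$, so $\Delta_C$ has degree at most three in that coordinate. For $\mathbf{w}=(0,1,\ldots,1)$ we obtain
\[
\mathbf{w}(\Delta_C)\geq D-3>D-\tfrac{10}3=\theta\,(N-1).
\]
This contradicts \eqref{eq:hm}.
\end{proof}

\begin{thm}\label{thm:bicanonical}
Let $g\geq3$. Every semistable point of $\HH_g^2$ is stable, and $\Phi$ is an isomorphism from $\FF^{ps}$ onto the semistable locus. In particular, $\HH_g^2\git\SL(V)\cong\Mb_g^{ps}$, and the bound $\nu\geq3$ in Theorem~\ref{thm:moduli} is optimal.
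\end{thm}

\begin{proof}
By Proposition~\ref{prop:potential}, the semistable locus is contained in $\Phi(\FF^{ps})$. The curves in $\FF^{ps}$ contain no lines, so they are determined by their Hurwitz forms. As they have finite automorphism groups, all semistable points have finite stabilizers. Hence all semistable orbits have the same dimension and are closed in the semistable locus. So they are stable.

Conversely, let $C_0$ be a pseudostable curve, and choose a smoothing over $\CC[[x]]$. The bicanonical Hurwitz form of the generic fiber is stable by Theorem~\ref{thm:smooth}. After a finite extension of $K$ and a change of coordinates over $K$, it has a semistable limit \cite[Lem.~5.3]{mumford}. The corresponding reduced limit $C$ is pseudostable and bicanonically embedded, by Proposition~\ref{prop:potential}. The stack of pseudostable curves is separated, so $C\cong C_0$. Therefore $\Phi(\FF^{ps})$ consists of stable points. The rest of the proof of Theorem~\ref{thm:moduli} now applies without change.
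\end{proof}

\end{document}
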